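# Martingale transport in $\mathbb R^d$: regularity of the irreducible paving, multiperiod duality, and the Ghoussoub–Kim–Lim conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lebesgue measure disintegrates along the irreducible convex paving of any two measures in convex order on $\mathbb R^d$ into absolutely continuous measures. On a $k$-dimensional component, the density to the power $1/(d-k)$ is concave. If the target is absolutely continuous, no martingale coupling charges the boundaries of the components. We deduce the polar structure, duality and dual attainment for multiperiod martingale transport with measurable rewards and absolutely continuous marginals, in every dimension. We also prove the extreme-point conjecture of Ghoussoub, Kim and Lim in every dimension. For singular marginals, measurable dual optimizers can fail to exist.

## 1. Introduction

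Let $\boldsymbol\mu=(\mu_0,\dots,\mu_n)$ be probability measures on $\mathbb R^d$ with finite first moments, increasing in the convex order $\le_c$. Let $\mathcal M(\boldsymbol\mu)$ be the set of laws of martingales $X=(X_0,\dots,X_n)$ with these marginals, and set
$$\mathbf S(c)=\sup_{P\in\mathcal M(\boldsymbol\mu)}P(c).$$
Write $\Delta X_t=X_t-X_{t-1}$ and $H\cdot X=\sum_{t=1}^nH_t(X_0,\dots,X_{t-1})\cdot\Delta X_t$. For one period we write $(\mu,\nu)$ and $(X,Y)$. The conditional law of $P$ given the starting point $x$ is $P_x$. Lebesgue and Hausdorff measures are $\mathcal L^d$ and $\mathcal H^k$.

### 1.1 Previous results

For $d=1$, Beiglböck and Juillet [BJ] decomposed the one-period problem into countably many intervals. Beiglböck, Nutz and Touzi [BNT] found the polar sets and proved duality with attainment for measurable rewards. Nutz, Stebegg and Tan [NST] did the same for any number of periods.

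For general $d$, De March and Touzi [DT, Theorem 2.1] found a coupling $\mu\otimes\kappa\in\mathcal M(\mu,\nu)$ such that, with $K(x)=\overline{\operatorname{conv}}\operatorname{supp}\kappa_x$,
$$Y\in K(X)\quad P\text{-a.s. for every }P\in\mathcal M(\mu,\nu).\tag{1}$$
The relative interiors $I(x)=\operatorname{ri}K(x)$ are equal or disjoint. They are the *components* of the *irreducible paving*; see also [GKL, OS]. The paving is determined $\mu$-a.e. In Section 2 we fix a Borel version, completed by singletons to a partition of $\mathbb R^d$.

Two obstacles have limited its use. First, mass can be sent to boundaries shared by several components. Second, Lebesgue measure can disintegrate into Dirac masses along disjoint segments in $\mathbb R^3$ [AKP]. To my knowledge, the best results so far are the following.

* **Disintegration.** For $\mu\ll\mathcal L^d$, absolute continuity on the components is known when their dimensions lie in $\{0,d-1,d\}$. In general it is a hypothesis of De March's structure theory [DM2, Assumption 2.1(iii)]. For the faces of a single convex function it was proved by Caravenna and Daneri [CD].
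* **Duality.** De March [DM1] proved one-period quasi-sure duality with attainment for $d\le2$, for $d=3$ with $\nu\ll\mathcal L^3$, and for all $d$ under the continuum hypothesis. His dual functions are not required to be measurable. Multiperiod attainment is proved in [CLS] for a different problem, where only the marginals of the individual coordinates are prescribed.
* **Geometry.** Ghoussoub, Kim and Lim [GKL, Conjecture 1] conjectured the following. If $\mu\ll\mathcal L^d$ and $P$ optimizes $E|X-Y|$ (with $\mu\wedge\nu=0$ for minimization), then $\operatorname{supp}P_x$ is the set of extreme points of its convex hull for $\mu$-a.e. $x$. They proved this for $d=2$ with compactly supported $\nu$, and in higher dimension under extra assumptions such as dual attainment. Their Conjecture 2 was disproved in [L, DM2].

### 1.2 New results

The first theorem removes both obstacles.

**Theorem 1 (regularity of the paving).** *Let $\mu\le_c\nu$ on $\mathbb R^d$.*

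*(a) There are a $\sigma$-finite measure $\lambda$ on the set of components and jointly measurable densities $\rho_L:L\to(0,\infty)$ such that*
$$\mathcal L^d=\int\rho_L\,\mathcal H^{\dim L}|_L\;\lambda(dL).$$
*If $k=\dim L<d$, then $\rho_L^{1/(d-k)}$ is concave. If $k=d$, then $\rho_L$ is constant.*

*(b) If $\nu\ll\mathcal L^d$, then $Y\in I(X)$ $P$-a.s. for every $P\in\mathcal M(\mu,\nu)$.*

Thus conditioning on the components preserves absolute continuity and log-concavity of densities, as in needle decompositions [Kl]. The exponent is sharp. If $Y=\xi X$ with $\xi$ independent and uniform on $\{1/2,3/2\}$, the components lie on rays, where $\rho_L$ is proportional to $|x|^{d-1}$. Products give the other values of $k$.

For several periods, let $I_t$ be the paving of $(\mu_{t-1},\mu_t)$, and put
$$\mathcal V=\{x\in(\mathbb R^d)^{n+1}:x_t\in I_t(x_{t-1})\text{ for }1\le t\le n\}.$$
Integrability of the dual functions must be relaxed already on the line, and we use the moderators of [BNT, NST]. A *position* consists of Borel functions $\psi_0,\dots,\psi_n:\mathbb R^d\to[0,\infty]$ and $f_1,\dots,f_n:\mathbb R^d\to\mathbb R$, with $f_t$ convex on each component of $I_t$. Its payoff and price are
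$$\Phi(x)=\sum_{t=0}^n\psi_t(x_t)+\sum_{t=1}^n\big(f_t(x_t)-f_t(x_{t-1})\big),$$
$$\operatorname{price}=\sum_{t=0}^n\mu_t(\psi_t)+\sum_{t=1}^n\ \sup_{P\in\mathcal M(\mu_{t-1},\mu_t)}\int\big(P_x(f_t)-f_t(x)\big)\,\mu_{t-1}(dx).$$
So $\Phi=\sum_t\varphi_t(x_t)$ with $\varphi_t=\psi_t+f_t-f_{t+1}$ and $f_0=f_{n+1}=0$. If each $f_t$ is $(\mu_{t-1}+\mu_t)$-integrable, the price is $\sum_t\mu_t(\varphi_t)$. For $d=1$ it is the moderated integral of [NST].

**Theorem 2 (complete duality).** *Let $d,n\ge1$ and $\mu_1,\dots,\mu_n\ll\mathcal L^d$.*

*(a) A Borel set $B$ is null for every $P\in\mathcal M(\boldsymbol\mu)$ if and only if $B\cap\mathcal V\subset\bigcup_t\{X_t\in N_t\}$ for some $\mu_t$-null sets $N_t$.*

*(b) For every upper semianalytic $c:(\mathbb R^d)^{n+1}\to[0,\infty]$,*
$$\mathbf S(c)=\min\{\operatorname{price}:\ \Phi+H\cdot X\ge c\text{ on }\mathcal V\},$$
*where the minimum is over positions and universally measurable $H$.*

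Section 6.2 shows that attainment fails without absolute continuity.

The next two theorems assume absolute continuity of the initial law only. Let $\Pi(x)$ be the orthogonal projection onto the direction space of $I_1(x)$, and let $\nabla_0$ be the gradient in $x_0$.

**Theorem 3 (first-order condition).** *Let $\mu_0\ll\mathcal L^d$, let $\mu_n$ have a finite moment of order $p\ge1$, and suppose*
$$|c(x)-c(x')|\le C|x-x'|(1+|x|+|x'|)^{p-1}.$$
*Let $P$ be optimal for $\mathbf S(c)$. Let $R\le P$ be a finite martingale measure such that $\nabla_0c$ exists $R$-a.e. Then there are a Borel vector field $b$ and Borel matrix fields $A_t$ with*
$$\Pi(X_0)\nabla_0c(X)=b(X_0)+\sum_{t=1}^nA_t(X_0,\dots,X_{t-1})\,\Delta X_t\qquad R\text{-a.e.}$$

For differentiable $c$ one takes $R=P$. For $n=1$, this is the condition obtained in [DM2] under the disintegration hypothesis.

**Theorem 4 (the Ghoussoub–Kim–Lim conjecture).** *Let $\mu\ll\mathcal L^d$ and let $P\in\mathcal M(\mu,\nu)$ maximize or minimize $E|X-Y|$. For $\mu$-a.e. $x$, the set $\Gamma_x=\operatorname{supp}P_x\setminus\{x\}$ is compact, and each of its points is an exposed point of $\operatorname{conv}\Gamma_x$. If $P$ is a maximizer, or if $\mu\wedge\nu=0$, then*
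$$\operatorname{supp}P_x=\operatorname{Ext}(\operatorname{conv}\operatorname{supp}P_x)\quad\text{for $\mu$-a.e. }x.$$

Finally, we obtain Strassen's theorem without extra randomness. For $d=1$ this is due to Nutz, Wang and Zhang [NWZ].

**Theorem 5.** *If $\mu\le_c\nu$, $\nu\ll\mathcal L^d$ and $Y\sim\nu$, there is a Borel map $T$ with $T(Y)\sim\mu$ and $E[Y\mid T(Y)]=T(Y)$.*

The main idea is in Proposition 3.2. The components are asymptotically faces of convex functions. When we cut them by two parallel transversal planes, both cross-sections are approximately Brenier images of *one* measure, the law of the supporting slope. Minkowski's determinant inequality then controls every intermediate cross-section.

## 2. Preliminaries

We use four standard facts.

**(F1)** Let $\kappa$ be a probability with finite first moment and $K=\overline{\operatorname{conv}}\operatorname{supp}\kappa$. Its barycenter lies in $\operatorname{ri}K$. Every convex subset of $K$ carrying $\kappa$ contains $\operatorname{ri}K$. Every $z\in\operatorname{ri}K$ is the barycenter of a probability $\theta\le C\kappa$ for some $C$. The last two claims hold because a dense convex subset of $K$ contains $\operatorname{ri}K$.

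**(F2)** Let $a_m$ be affine functions on a relatively open convex set $L$, and let $z\in L$. If $\liminf a_m\ge0$ on $L$ and $a_m(z)\to0$, then $a_m\to0$ on $L$. If $(a_m)$ is pointwise bounded below on $L$ and bounded at $z$, it is pointwise bounded. To see this, write $z$ as a strict convex combination of a given $y\in L$ and another point of $L$.

**(F3)** Suppose the marginals have finite $p$-th moments, and $c$ is upper semicontinuous with $|c|\le C(1+|x|^p)$. For each $\varepsilon>0$ there are continuous $\varphi_t=O(1+|x_t|^p)$ and bounded continuous $H$ with
$$\sum_t\varphi_t(X_t)+H\cdot X\ge c\ \text{ everywhere},\qquad\sum_t\mu_t(\varphi_t)\le\mathbf S(c)+\varepsilon.$$
See [BHP, Z]. The proof works in every dimension: apply the minimax theorem to $P(c-H\cdot X)$ on the compact set of all couplings, then apply Kantorovich duality.

**(F4)** A sequence of nonnegative random variables has forward convex combinations that converge a.s. in $[0,\infty]$ [DS, Lemma A1.1]. "Forward" means that the $m$-th combination uses only indices $\ge m$. Finitely many sequences can be treated with the same weights.

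We give the nonempty closed convex sets the Polish topology of pointwise convergence of distance functions. We identify a relatively open convex set $L$ with its closure. The relation $y\in L$, the dimension and the affine hull are Borel. One can choose a dense sequence $z_0(L),z_1(L),\dots$ in $L$ in a Borel way.

Fix $\mu\le_c\nu$ and a Borel version of $\kappa$ in (1), with barycenter $x$ for every $x$. The map $K$ is Borel. By Lusin's theorem there are increasing compact sets $E_j$ on which $K$ is continuous and whose union $E$ has full $\mu$-measure.

The idea that sequences of convex functions detect the paving appears in [DT, OS, ST]. We need the following form.

**Lemma 2.1.** *There are convex $u_j:\mathbb R^d\to\mathbb R$ and continuous $\alpha_j,\xi_j$ such that $g_j(x,y)=u_j(y)-\alpha_j(x)-\xi_j(x)\cdot y$ satisfies*
$$g_j(x,y)\ge\mathbf 1_{E_j}(x)\operatorname{dist}(y,K(x)).\tag{2}$$
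*Moreover, the convex sets $J(x)=\{y:g_j(x,y)\to0\}$ have these properties:*

1. *$Y\in J(X)$ a.s. under every $P\in\mathcal M(\mu,\nu)$.*
2. *After shrinking the $E_j$, with $E$ still of full measure, $\operatorname{ri}K(x)\subset J(x)\subset K(x)$ for all $x\in E$.*

*Proof.* Let $c_j$ be the right side of (2). It is upper semicontinuous, convex in $y$, and between $0$ and $|x-y|$. By (1), $\mathbf S(c_j)=0$. By (F3) there are $\varphi_0,\varphi_1,h$ with
$$\varphi_0(x)+\varphi_1(y)+h(x)\cdot(y-x)\ge c_j(x,y),\qquad\mu(\varphi_0)+\nu(\varphi_1)\le2^{-j}.$$
Put
$$u_j(y)=\sup_x\big[c_j(x,y)-\varphi_0(x)-h(x)\cdot(y-x)\big]\le\varphi_1(y),$$
and $g_j(x,y)=u_j(y)+\varphi_0(x)+h(x)\cdot(y-x)$. Then $u_j$ is finite and convex, (2) holds, and $P(g_j)\le2^{-j}$ for every martingale coupling $P$. This gives property 1.

By (2), $J(x)\subset K(x)$ on $E$. For a.e. $x$, the set $J(x)$ carries $\kappa_x$, so it contains $\operatorname{ri}K(x)$ by (F1). Inner regularity gives property 2. ∎

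Suppose $x,x'\in E$ and $z\in\operatorname{ri}K(x)\cap\operatorname{ri}K(x')$. Applying (F2) to $g_j(x',\cdot)-g_j(x,\cdot)$ gives $\operatorname{ri}K(x)\subset J(x')\subset K(x')$. By symmetry, $K(x)=K(x')$.

We may therefore define $I(y)=\operatorname{ri}K(x)$ if $y\in\operatorname{ri}K(x)$ for some $x\in E$, and $I(y)=\{y\}$ otherwise. The family $K(E)$ is $\sigma$-compact, so $I$ is Borel by the Lusin–Souslin theorem. Since $K$ is continuous on each $E_j$, the map $K:E\to K(E)$ has a Borel right inverse. Thus measures on the components in $K(E)$ lift to measures on $E$.

## 3. Proof of Theorem 1

### 3.1 A Brunn–Minkowski inequality for cross-sections

The first lemma is a form of displacement convexity along generalized geodesics [M; AGS, Chapter 9].

**Lemma 3.1.** *Let $\sigma\ll\mathcal L^r$ be a probability, let $v_0,v_1:\mathbb R^r\to\mathbb R$ be convex, and let $a_0,a_1\ge0$. Put $v_t=(1-t)v_0+tv_1$ and $a_t=(1-t)a_0+ta_1$. If $a_t^r(\nabla v_t)_\#\sigma\le\mathcal L^r$ for $t=0,1$, then this holds for all $t\in[0,1]$.*

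*Proof.* For convex $v$, the Monge–Ampère measure $M_v(B)=\mathcal L^r(\partial v(B))$ has absolutely continuous part $\det D^2v\cdot\mathcal L^r$, where $D^2v$ is the Alexandrov Hessian [M, Section 4]. Hence
$$a^r(\nabla v)_\#\sigma\le\mathcal L^r\iff a^r\sigma\le M_v\iff a\,(d\sigma/d\mathcal L^r)^{1/r}\le(\det D^2v)^{1/r}\ \text{ a.e.}$$
For the first equivalence, test with $\partial v(B)$ in one direction and with $(\nabla v)^{-1}(B)$ in the other. The lemma follows because $\det^{1/r}$ is concave on positive semidefinite matrices. ∎

Let $0<k<d$ and $r=d-k$, and write points as $(w,z)\in\mathbb R^k\times\mathbb R^r$. Consider those $x\in E$ for which $\operatorname{aff}K(x)$ is the graph of an affine map $e_x:\mathbb R^k\to\mathbb R^r$. For a finite measure $\eta$ on such points, let $\eta_w$ be its image under $x\mapsto e_x(w)$.

**Proposition 3.2.** *Let $w_0,w_1\in\mathbb R^k$ and $a_0,a_1\ge0$. Suppose that for $i=0,1$,*
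$$(w_i,e_x(w_i))\in J(x)\ \text{ for $\eta$-a.e. }x,\qquad a_i^r\eta_{w_i}\le\mathcal L^r.$$
*Then $a_t^r\eta_{w_t}\le\mathcal L^r$ for all $t\in[0,1]$, where $w_t=(1-t)w_0+tw_1$.*

*Proof.* The hypotheses pass to restrictions of $\eta$, and the conclusion passes to increasing limits. By Egorov's theorem we may therefore assume that $\eta$ is carried by a subset of one $E_{j_0}$ on which

* $|e_x(w_i)|\le M$ and $\operatorname{Lip}(e_x)\le M$, and
* $g_j(x,(w_i,e_x(w_i)))\le\varepsilon_j$, where $\varepsilon_j\to0$.

Rescaling the $a_i$, we may also assume that $\eta$ is a probability.

Let $X\sim\eta$ and $Z_i=e_X(w_i)$. Let $\xi_j''$ be the last $r$ coordinates of $\xi_j$. Put $\Xi_j=\xi_j''(X)+U/j$, with $U$ independent and uniform on the unit ball. The law of $\Xi_j$ is absolutely continuous and has bounded support.

By Brenier's theorem there are finite convex functions $v_{ij}$ such that $Z_{ij}=\nabla v_{ij}(\Xi_j)$ has the law of $Z_i$ and
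$$E[\Xi_j\cdot Z_{ij}]\ge E[\Xi_j\cdot Z_i].$$
In particular $E\,u_j(w_i,Z_{ij})=E\,u_j(w_i,Z_i)$. For $j\ge j_0$, (2) now gives
$$\begin{aligned}\frac{E|Z_{ij}-Z_i|}{1+M}&\le E\,g_j(X,(w_i,Z_{ij}))\\&=E\,g_j(X,(w_i,Z_i))-E\big[\xi_j''(X)\cdot(Z_{ij}-Z_i)\big]\le\varepsilon_j+\frac{2M}j.\end{aligned}$$
Thus $(1-t)Z_{0j}+tZ_{1j}$ converges in $L^1$ to $(1-t)Z_0+tZ_1=e_X(w_t)$. By Lemma 3.1, $a_t^r$ times the law of $(1-t)Z_{0j}+tZ_{1j}$ is at most $\mathcal L^r$. This bound passes to weak limits. ∎

### 3.2 Absolute continuity and boundaries

Theorem 1 is immediate for components of dimension $0$. It is also immediate in dimension $d$, since those components are countably many and have null boundaries.

The other components split into countably many Borel classes of the following kind. After a permutation of coordinates and a translation, every component in the class has the form
$$L_q=\{(w,e_q(w)):w\in\Omega_q\},$$
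where $\Omega_q\subset\mathbb R^k$ is open and convex, $0\in\Omega_q$, and $e_q$ is affine. The label is $q=e_q(0)$. By disjointness it determines the component, and the labels form a Borel set $\mathsf Q\subset\mathbb R^r$. We fix one class.

**Lemma 3.3.** *Let $\eta$ be a finite measure on points $x\in E$ whose components are in the class. If $(w,e_x(w))\in J(x)$ $\eta$-a.e. and $\eta_w\ll\mathcal L^r$, then the law $\eta_0$ of the label is absolutely continuous.*

*Proof.* Restrict $\eta$ to the set where $-w/m\in\Omega_q$ and the density of $\eta_w$ at $e_x(w)$ is at most $m$. These sets exhaust $\eta$ as $m\to\infty$. Apply Proposition 3.2 with
$$w_0=w,\quad w_1=-w/m,\quad a_0=m^{-1/r},\quad a_1=0,\quad t=m/(m+1).$$
Then $w_t=0$ and $a_t>0$. ∎

*Proof of Theorem 1(b).* Restrict $P$ to the event that $X\in E$ and $I(X)$ is in the class. Since $Y\in J(X)\subset K(X)$, we can write $Y=(W,e_X(W))$ with $W\in\overline{\Omega_q}$, where $q=e_X(0)$.

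The law of $Y$ is absolutely continuous. Hence so is the law of $W$, and so is the conditional law of $e_X(w)$ given $W=w$, for almost every $w$. By Lemma 3.3, the conditional law of $q$ given $W=w$ is absolutely continuous.

Therefore $(q,W)$ has an absolutely continuous law on $\mathbb R^r\times\mathbb R^k$. The set $\{(q,w):w\in\partial\Omega_q\}$ is Lebesgue-null by Fubini's theorem. So $W\in\Omega_q$ a.s. ∎

### 3.3 Concavity

*Proof of Theorem 1(a).* On $\mathsf Q_w=\{q:w\in\Omega_q\}$, the Borel map $q\mapsto e_q(w)$ is injective. So
$$m_w(B)=\mathcal L^r\{e_q(w):q\in B\}$$
is a $\sigma$-finite measure on $\mathsf Q_w$. Lemma 3.3, applied to lifts of its finite restrictions, shows that $m_w\ll\mathcal L^r$. Write its density as $\tau_w^r$ with $0\le\tau_w<\infty$. Note that $\tau_0=1$.

Fix $w_0,w_1,t$ and rational $a_0,a_1\ge0$. Let $B\subset\mathsf Q_{w_0}\cap\mathsf Q_{w_1}$ be a bounded Borel set on which $\tau_{w_i}\ge a_i$ for $i=0,1$. Proposition 3.2 applies to the lift of $\mathcal L^r|_B$ and gives $\tau_{w_t}\ge a_t$ a.e. on $B$. Hence
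$$\tau_{w_t}\ge(1-t)\tau_{w_0}+t\tau_{w_1}\quad\text{a.e. on }\mathsf Q_{w_0}\cap\mathsf Q_{w_1}.\tag{3}$$

Let $\Lambda\supset\mathbb Q^k$ be a countable $\mathbb Q$-linear subspace of $\mathbb R^k$. For a.e. $q$, (3) holds for all $w_0,w_1\in\Lambda\cap\Omega_q$ and all rational $t$. Since $\tau\ge0$, it follows that
$$\tau_{w'}(q)\ge\big(1-|w'-w|/\delta\big)\,\tau_w(q)$$
whenever $w,w'\in\Lambda\cap\Omega_q$ and $B(w,\delta)\subset\Omega_q$. Indeed, take $w_0=w$ and $w_1=w+(w'-w)/t$ with rational $t>|w'-w|/\delta$.

Thus $w\mapsto\tau_w(q)$ is positive on $\Lambda\cap\Omega_q$ and has a locally Lipschitz logarithm. It extends to a positive concave function $\bar\tau_q$ on $\Omega_q$. This extension is determined by the values on $\mathbb Q^k$, so it is jointly measurable and does not depend on $\Lambda$. Any given $w$ lies in some $\Lambda$, so $\bar\tau_q(w)=\tau_w(q)$ for a.e. $q\in\mathsf Q_w$.

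By Fubini's theorem, every Borel subset $A$ of the union of the class satisfies
$$\mathcal L^d(A)=\int_{\mathsf Q}\int_{\Omega_q}\mathbf 1_A(w,e_q(w))\,\bar\tau_q(w)^{d-k}\,dw\,dq.$$
On $L_q$, the measure $dw$ is a constant multiple of $\mathcal H^k$. Summing over the classes completes the proof. ∎

## 4. Proof of Theorem 2

By Theorem 1(b), every $P\in\mathcal M(\boldsymbol\mu)$ is concentrated on $\mathcal V$. Let $\kappa^t$ be the kernel in (1) for $(\mu_{t-1},\mu_t)$. Let $G_t$ be a Borel set of full $\mu_{t-1}$-measure on which $\kappa^t_x(I_t(x))=1$ and $I_t(x)=\operatorname{ri}\overline{\operatorname{conv}}\operatorname{supp}\kappa_x^t$.

### 4.1 Polar sets

For one period, compare [DT, C]. The "if" part of (a) is clear.

Suppose that $B\cap\mathcal V$ has no cover of the stated form. By Kellerer's theorem [K; BGMS, Proposition 2.1], some coupling of $\boldsymbol\mu$ charges it. So there is a nonzero measure $\pi$ on $B\cap\mathcal V$ whose marginals are at most $\mu_t$.

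By (F1), after restricting $\pi$ there is a constant $C$ with the following property. For $\pi$-a.e. $x$ and all $t$, some probability $\theta^t_{x_{t-1},x_t}\le C\kappa^t_{x_{t-1}}$ has barycenter $x_t$. Choose these measurably by the Jankov–von Neumann theorem.

Let $\pi^t$ be the projection of $\pi$ on $(x_0,\dots,x_t)$. We construct $P^t\in\mathcal M(\mu_0,\dots,\mu_t)$ with $P^t\ge(1+C)^{-t}\pi^t$, starting from $P^0=\mu_0$.

Given $P^{t-1}$, put $P^\circ=P^{t-1}\otimes\kappa^t$. Write $\omega=(x_0,\dots,x_{t-1})$, and define
$$\Lambda(d\omega,dy,d\omega',dz)=(1+C)^{1-t}\,\pi^t(d\omega,dy)\,P^\circ(d\omega'\mid X_t=y)\,\theta^t_{x_{t-1},y}(dz).$$
Its projections satisfy $\Lambda_{\omega'y}\le P^\circ$ and $\Lambda_{\omega z}\le CP^\circ$. Therefore
$$P^t:=P^\circ+\frac{\Lambda_{\omega y}-\Lambda_{\omega z}+\Lambda_{\omega'z}-\Lambda_{\omega'y}}{1+C}\ \ge\ (1+C)^{-t}\pi^t.$$
The perturbation changes neither the law of the past nor the last marginal. It preserves the martingale property, because $z$ has conditional mean $y$ given $(\omega,y,\omega')$. This completes the induction, and $P^n(B)>0$. ∎

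### 4.2 Duality

Say that a position *dominates* an arbitrary function $c\ge0$ if $Q(c)\le Q(\Phi)$ for every finitely supported martingale law $Q$ on $\mathcal V$. Let $\mathbf D(c)$ be the infimum of the prices of such positions. We follow the capacity method of [K, BNT, NST].

**Step 1. If a position of finite price dominates an upper semianalytic $c$, then after setting the $\psi_t$ to $\infty$ on null sets, $\Phi+H\cdot X\ge c$ on $\mathcal V$ for some universally measurable $H$.**

This is backward induction as in [BN]. Put $A_n=\{\psi_n<\infty\}$ and
$$A_{t-1}=\{x\in G_t:\psi_{t-1}(x)<\infty,\ \kappa^t_x(A_t)=1\}.$$
Each $A_t$ has full $\mu_t$-measure. Set $\psi_t=\infty$ off $A_t$. By (F1), $\operatorname{conv}(A_t\cap I_t(x))=I_t(x)$ for $x\in A_{t-1}$.

Call a path admissible if $x_s\in A_s$ and $x_s\in I_s(x_{s-1})$ at all its dates. On admissible paths let $U_n=c-\Phi$. For admissible $\omega=(x_0,\dots,x_{t-1})$ and $z\in I_t(x_{t-1})$, define
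$$\hat U_t(\omega,z)=\sup\sum_i\lambda_iU_t(\omega,y_i),\qquad U_{t-1}(\omega)=\hat U_t(\omega,x_{t-1}).$$
The supremum is over finite convex combinations $z=\sum_i\lambda_iy_i$ with $y_i\in A_t\cap I_t(x_{t-1})$. These functions exceed $-\infty$ and are upper semianalytic [BS, Proposition 7.47].

The value $U_0(x_0)$ is a supremum of $Q(c-\Phi)$ over finitely supported martingale laws on $\mathcal V$. So $U_0\le0$. A concave function with values in $(-\infty,\infty]$ on a relatively open convex set is finite if it is finite at one point. By forward induction, all $\hat U_t$ and $U_t$ are finite.

Let $H_t(\omega)$ be the supergradient of least norm of $\hat U_t(\omega,\cdot)$ at $x_{t-1}$. It is universally measurable, since it is determined by the values at $x_{t-1}$ and at the points $z_i(I_t(x_{t-1}))$. Then $U_t\le U_{t-1}+H_t\cdot\Delta X_t$. Summing proves the claim on admissible paths. On the rest of $\mathcal V$ we have $\Phi=\infty$.

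**Step 2. If $\Phi+H\cdot X\ge c\ge0$ on $\mathcal V$, then $\mathbf S(c)\le\operatorname{price}$.**

Assume the price is finite, and let $P\in\mathcal M(\boldsymbol\mu)$. Let $h_t(x)$ be the subgradient of least norm of $f_t|_{I_t(x)}$ at $x$. Then
$$\Phi+H\cdot X=\sum_t\psi_t(X_t)+\sum_t\big[f_t(X_t)-f_t(X_{t-1})-h_t(X_{t-1})\cdot\Delta X_t\big]+(H+h)\cdot X.$$
The two sums are nonnegative, and their total expectation is at most the price. So the last term has an integrable negative part. A discrete-time martingale transform with this property has mean zero [JS, Theorems 1 and 2]. Hence $P(c)\le\operatorname{price}$.

Steps 1 and 2 give $\mathbf S\le\mathbf D$ on upper semianalytic functions.

**Step 3. If $0\le c_m\uparrow c$ and $s=\sup_m\mathbf D(c_m)<\infty$, then some position of price at most $s$ dominates $c$.**

Take positions $(\psi^m,f^m)$ dominating $c_m$, with prices at most $s+1/m$. Adding to $f_t^m$ a Borel function that is affine on each component affects neither price nor domination. Subtracting tangents, we may assume that
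$$f^m_t\ge0,\qquad f^m_t(z_0(L))=0\ \text{ for every component }L\text{ of }I_t.$$
All these properties survive forward convex combinations. By (F4), we may assume that the following converge in $[0,\infty]$:

* $\psi_t^m$, $\mu_t$-a.e.;
* $f_t^m$, $(\mu_{t-1}+\mu_t)$-a.e.;
* $\delta_t^m(x):=\kappa_x^t(f^m_t)-f^m_t(x)$, $\mu_{t-1}$-a.e.

By Fatou's lemma, the first and third limits are finite a.e.

Take $x\in G_t$ with $\sup_m\delta_t^m(x)<\infty$, and put $L=I_t(x)$. On $L$ write $f_t^m=a_m+D_m$, where $a_m$ is a tangent at $x$. Then $D_m\ge0$ is convex and $\kappa_x^t(D_m)=\delta_t^m(x)$. By (F1) and Jensen's inequality,
$$D_m(y)\le C(x,y)\,\delta_t^m(x)\qquad(y\in L).$$
Also $a_m\ge-D_m$, with equality at $z_0(L)$. By (F2), $(a_m)$ is pointwise bounded on $L$, and hence so is $(f_t^m)$.

The union of the components on which $(f_t^m)$ is pointwise bounded is Borel, since it suffices to test at the points $z_i(L)$. It has full $\mu_{t-1}$-measure. By Theorem 1(b), it also has full $\mu_t$-measure. Put $f_t=\limsup_mf_t^m$ on this union and $f_t=0$ elsewhere. This function is Borel, finite, and convex on each component.

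Let $A_t$ be a Borel set of full $\mu_t$-measure on which $\psi_t^m$ has a finite limit, $f_t^m\to f_t$ and $f_{t+1}^m\to f_{t+1}$. Put $\psi_t=\lim_m\psi_t^m$ on $A_t$ and $\psi_t=\infty$ elsewhere.

For $P\in\mathcal M(\mu_{t-1},\mu_t)$, Fatou's lemma for $P_x$ and then for $\mu_{t-1}$ gives
$$\int\big(P_x(f_t)-f_t(x)\big)\,d\mu_{t-1}\le\liminf_m\int\big(P_x(f^m_t)-f^m_t(x)\big)\,d\mu_{t-1}.$$
Together with Fatou's lemma for the $\psi_t$, this shows that the new position has price at most $s$.

Finally, let $Q$ be a finitely supported martingale law on $\mathcal V$ with $Q(\Phi)<\infty$. Its atoms lie in $\prod_tA_t$. Hence $Q(\Phi)=\lim Q(\Phi^m)\ge\lim Q(c_m)=Q(c)$.

**Step 4. $\mathbf D(c)\le\mathbf S(c)$ for bounded upper semicontinuous $c\ge0$.**

Take $\varphi_t,H$ from (F3). Put $f_0=f_{n+1}=0$. For $t=n,\dots,1$, let $f_t$ be the convex envelope of $\varphi_t+f_{t+1}$ on $\mathbb R^d$. Backward induction gives
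$$\sum_{s<t}\varphi_s(x_s)+\sum_{s\le t}H_s\cdot(x_s-x_{s-1})+f_t(x_t)\ge0.$$
For the induction step, set $x_{t+1}=x_t$ and use that the two sums are affine in $x_t$.

It follows that each $f_t$ is finite and that $\psi_t:=\varphi_t+f_{t+1}-f_t\ge0$, including for $t=0$. Each $f_t$ has an affine minorant and at most linear growth, so it is integrable. This position dominates $c$ and has price $\sum_t\mu_t(\varphi_t)\le\mathbf S(c)+\varepsilon$.

**Step 5. Conclusion.**

Let $\mathcal U$ be the set of bounded nonnegative upper semicontinuous functions. We have $\mathbf D=\mathbf S$ on $\mathcal U$. Since $\mathcal M(\boldsymbol\mu)$ is weakly compact, $\mathbf D$ is continuous along decreasing sequences in $\mathcal U$. By Step 3 it is continuous along all increasing sequences. Choquet's capacitability theorem, in the functional form used in [NST, proof of Theorem 5.2], gives for upper semianalytic $c$
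$$\mathbf D(c)=\sup\{\mathbf D(g):g\in\mathcal U,\ g\le c\}\le\mathbf S(c).$$
If $\mathbf S(c)<\infty$, Step 3 with $c_m=c$ and Step 1 produce a minimizer. If $\mathbf S(c)=\infty$, take $\psi_0\equiv\infty$. ∎

## 5. Proofs of Theorems 3 and 4

Assume the hypotheses of Theorem 3 and write $I=I_1$. For a law $Q$ of $(X_1,\dots,X_n)$, put $F_Q(x)=Q(c(x,\cdot))$. Let $\mathcal Q_x$ be the set of such laws that are bounded by a multiple of $P_x$ and make $(x,X_1,\dots,X_n)$ a martingale.

The following inequality replaces dual attainment, which is not available here.

**Lemma 5.1.** *There are a Borel set $E'$ of full $\mu_0$-measure and a map $h:E'\to\mathbb R^d$, not necessarily measurable, with the following property. If $x,x'\in E'$ lie in the same component, $Q\in\mathcal Q_x$ and $Q'\in\mathcal Q_{x'}$, then*
$$F_Q(x')-F_Q(x)+F_{Q'}(x)-F_{Q'}(x')\le(h(x)-h(x'))\cdot(x'-x).\tag{4}$$

*Proof.* Take $(\varphi^m,H^m)$ from (F3) with $\varepsilon=2^{-m}$, and put
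$$W_m=\sum_t\varphi^m_t(X_t)+H^m\cdot X-c\ge0.$$
Then $P(W_m)\le2^{-m}$. Extend $\mu_0\otimes\kappa$ to some $\tilde P\in\mathcal M(\boldsymbol\mu)$. The numbers $\tilde P(W_m)$ are bounded.

By (F4), after forward convex combinations there is a Borel set $E'\subset E$ of full measure on which
$$P_x(W_m(x,\cdot))\to0,\qquad\sup_m\tilde P_x(W_m(x,\cdot))<\infty.$$
We may also require that $P_x$ and $\tilde P_x$ be martingale laws started at $x$ with finite $p$-th moments, and that $X_1\sim\kappa_x$ under $\tilde P_x$.

Put $\ell_{m,x}(z)=\varphi_0^m(x)+H_1^m(x)\cdot(z-x)$. Let $Q$ be any martingale law for $(X_1,\dots,X_n)$ with finite $p$-th moments and mean $z$. Integrate $W_m(x',\cdot)-W_m(x,\cdot)$ against $Q$. The terms $\varphi_t^m$ with $t\ge1$ cancel, and the terms with $H_t^m$, $t\ge2$, have mean zero. Since $W_m\ge0$,
$$\ell_{m,x'}(z)-\ell_{m,x}(z)\ge F_Q(x')-F_Q(x)-Q(W_m(x,\cdot)).\tag{5}$$

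Let $x,x'\in E'$ lie in a component $L$, and let $z\in L$. By (F1), multiplying $\tilde P_x$ by a bounded density depending only on $X_1$ produces such a $Q$ with mean $z$. So the left side of (5) is bounded below in $m$. By symmetry it is bounded. As $z\in L$ was arbitrary, $\Pi(x)(H_1^m(x')-H_1^m(x))$ is bounded.

Fix a free ultrafilter on $\mathbb N$, and a point $x_L\in E'\cap L$ in each component that meets $E'$. For $x\in E'\cap L$, let $h(x)$ be the limit of $\Pi(x)(H_1^m(x)-H_1^m(x_L))$ along the ultrafilter.

Now apply (5) with $Q\in\mathcal Q_x$ and $z=x$. Add the same inequality with $x,x'$ exchanged and $Q'$ in place of $Q$. The left sides sum to $(H_1^m(x)-H_1^m(x'))\cdot(x'-x)$, and the error terms tend to zero. This gives (4). ∎

*Proof of Theorem 3.* Normalize $R$ to a probability, and write $E_R$ for its expectation. Let $|\zeta|\le1$ be such that $R^\pm=(1\pm\zeta)R$ are martingale laws with the same initial law as $R$. We first show that
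$$E_R[\zeta\,\Pi(X_0)\nabla_0c(X)]=0.\tag{6}$$

For $R$-almost every starting point $x$, we have $x\in E'$ and $R^\pm_x\in\mathcal Q_x$. By dominated convergence, $F_x^\pm:=F_{R_x^\pm}$ is differentiable at $x$. Its gradient along $I(x)$ is
$$g^\pm(x)=\Pi(x)R_x^\pm(\nabla_0c(x,\cdot)).$$
Let $B$ be the Borel set of these $x$ with $g^+(x)\ne g^-(x)$. It meets no singleton component.

Fix a component $L$ of dimension $k\ge1$. Cover $B\cap L$ by countably many sets $B'$, each with vectors $\bar g^\pm$ parallel to $L$, a vector $\bar h$ and a number $\varepsilon>0$, such that $|\bar g^+-\bar g^-|>12\varepsilon$ and, for all $x,x'\in B'$,
$$|h(x)-\bar h|\le\varepsilon,\qquad|F_x^\pm(x')-F_x^\pm(x)-\bar g^\pm\cdot(x'-x)|\le2\varepsilon|x'-x|.$$
To obtain the cover, approximate $g^\pm(x)$ and $h(x)$ from countable dense sets. Then sort the points by a radius on which the differentiability estimate holds, and cut into sets of smaller diameter.

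Inequality (4) with $Q=R_x^+$ and $Q'=R_{x'}^-$, used in both orders, gives
$$|(\bar g^+-\bar g^-)\cdot(x'-x)|\le6\varepsilon|x'-x|\qquad(x,x'\in B').$$
So $B'$ lies in a Lipschitz hypersurface of $\operatorname{aff}L$. Hence $\mathcal H^k(B\cap L)=0$ for every $L$. By Theorem 1(a), $\mu_0(B)=0$, which proves (6).

Let $Z$ be a coordinate of $\Pi(X_0)\nabla_0c(X)$, and let $Z_t=E_R[Z\mid\mathcal F_t]$ for the canonical filtration. Fix $t\ge1$ and put $\gamma=(1+|\Delta X_t|+|Z_t|)^{-2}$. Conditional least squares with weight $\gamma$ gives $\mathcal F_{t-1}$-measurable $\alpha,\beta$ such that $N=Z_t-\alpha-\beta\cdot\Delta X_t$ satisfies
$$E_R[\gamma N\mid\mathcal F_{t-1}]=0,\qquad E_R[\gamma N\Delta X_t\mid\mathcal F_{t-1}]=0.$$
Put $\zeta=\gamma N/(1+|\alpha|+|\beta|)^2$. Then $\zeta$, $\zeta\alpha$ and $\zeta\beta\cdot\Delta X_t$ are bounded by $1$, and $\zeta$ is admissible in (6). So
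$$0=E_R[\zeta Z]=E_R[\zeta Z_t]=E_R[\zeta N].$$
This forces $N=0$. Conditioning on $\mathcal F_{t-1}$ gives $\alpha=Z_{t-1}$, so $Z_t-Z_{t-1}=\beta\cdot\Delta X_t$. Sum over $t$. ∎

*Proof of Theorem 4.* Apply Theorem 3 to $c=\pm|x-y|$ and the martingale measure $R=P|_{\{X\ne Y\}}$. By (1), $\Pi(X)$ fixes $Y-X$. So for $\mu$-a.e. $x$ with $P_x\ne\delta_x$, there are $A,b$ such that under $R_x$ the increment $Y-x$ lies in
$$\Sigma=\{z\ne0:\ z/|z|=b+Az\}.$$
The analysis of this set follows [GKL, DM2]. The increment has mean zero, so $b$ is the mean of a nonconstant unit vector. Thus $|b|<1$.

If $z=su\in\Sigma$ with $s>0$ and $|u|=1$, then $(\mathrm{Id}-sA)u=b$. So $s$ is a root of the polynomial
$$|\operatorname{adj}(\mathrm{Id}-sA)\,b|^2-\det(\mathrm{Id}-sA)^2,$$
which is negative at $s=0$. Only finitely many radii occur, so $\Sigma$ is compact. Hence $\Gamma_x=\operatorname{supp}R_x$ is a compact subset of $x+\Sigma$.

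Fix $z_0\in\Sigma$ and put $u_0=z_0/|z_0|$. The affine function $z\mapsto u_0\cdot(b+Az)$ is at most $1$ on $\Sigma$ and equals $1$ at $z_0$. Equality at $z\in\Sigma$ requires $z=sz_0$ with $s>0$, and then $(s-1)Az_0=0$. Since $Az_0=u_0-b\ne0$, we get $s=1$. So every point of $\Gamma_x$ is exposed.

It remains to exclude an atom of $P_x$ at $x$ when $P_x\ne\delta_x$. If $\mu\wedge\nu=0$, then $P(X=Y)=0$.

Suppose instead that $P$ is a maximizer. Let $x\ne x'$ be points of $E'$ in one component, with $P_x(\{x\})>0$ and $P_{x'}(\{x'\})>0$. Inequality (4) with $Q=\delta_x$ and $Q'=\delta_{x'}$ gives $|h(x)-h(x')|\ge2$. So each component contains only countably many such points. By Theorem 1(a), those in components of positive dimension form a $\mu$-null set. On singleton components, $P_x=\delta_x$ for a.e. $x$. ∎

## 6. Two complements

### 6.1 Proof of Theorem 5

Let $\mu_L,\nu_L$ be the conditional measures on the components. By Theorem 1, for a.e. $L$ we have $\mu_L\otimes\kappa\in\mathcal M(\mu_L,\nu_L)$, and either $L$ is a point or $\nu_L$ is atomless.

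The laws under which $X$ is a function of $Y$ form a Borel set, and $Y$ determines $L$. By measurable selection it therefore suffices to treat one component $L$, open in $\mathbb R^k$ with $k\ge1$.

*A discrete intermediate measure.* Fix affinely independent $y_0,\dots,y_k\in L$, with barycentric coordinates $\lambda_i$. For $x\in E\cap L$, (F1) gives probabilities $\theta_i\le C\kappa_x$ with barycenters $y_i$. For $z$ near $x$,
$$\kappa_x+\sum_i(\lambda_i(z)-\lambda_i(x))\theta_i$$
is a probability with barycenter $z$, and it is affine in $z$. So every probability with barycenter $x$ that is supported close enough to $x$ is $\le_c\kappa_x$.

Take the product measure with barycenter $x$ on the vertices of the dyadic cube containing $x$, at the first level where it is $\le_c\kappa_x$. Integrating in $x$ gives a measure $\theta$ carried by a countable set, with $\mu_L\le_c\theta\le_c\nu_L$.

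*Removing the randomness.* Consider families $(\beta_z)$ in $L^\infty(\nu_L)$, indexed by the atoms of $\theta$, with
$$\beta_z\ge0,\qquad\sum_z\beta_z\le1,\qquad\int(1,y)\beta_z\,d\nu_L=\theta(\{z\})(1,z).$$
They form a convex set, compact in the product weak* topology and nonempty by Strassen's theorem. Necessarily $\sum_z\beta_z=1$.

At an extreme point, no two coordinates exceed some $\varepsilon>0$ on a common set of positive measure. Otherwise, since $\nu_L$ is atomless, we could perturb them by a nonzero bounded function on that set orthogonal to $1$ and $y$. So an extreme point is a partition. It defines $Z=Z(Y)\sim\theta$ with $E[Y\mid Z]=Z$.

By Lyapunov's convexity theorem, bisect each cell repeatedly into parts of equal mass and equal barycenter. The resulting binary digits define a uniform variable $U=U(Y)$, independent of $Z$, with $E[Y\mid Z,U]=Z$. Choose $X$ as a function of $(Z,U)$ so that $(X,Z)$ is a martingale coupling of $\mu_L$ and $\theta$. Then $E[Y\mid X]=E[Z\mid X]=X$. ∎

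### 6.2 Attainment fails for singular marginals

**Proposition 6.1.** *There are compactly supported $\mu\le_c\nu$ on $\mathbb R^5$, a bounded continuous $c\ge0$ and an optimizer $P$ such that no real-valued measurable $\varphi_0,\varphi_1$ and no $h$ satisfy*
$$\varphi_0(X)+\varphi_1(Y)+h(X)\cdot(Y-X)=c(X,Y)\quad P\text{-a.s.}\tag{7}$$

A measurable dual optimizer with no duality gap would satisfy (7), under any notion of price that bounds the expected payoff. The use of an irrational rotation is borrowed from counterexamples in classical transport; see [BLS].

*Proof.* Fix an irrational $\alpha$. For $s\in\mathbb T=\mathbb R/\mathbb Z$ and $i\in\{0,1\}$, put
$$y(s,i)=(\cos2\pi s,\sin2\pi s,\cos4\pi s,\sin4\pi s,i).$$
Let $x(s)$ be the center of the rectangle with vertices $y(s,i)$ and $y(s+\alpha,i)$, $i=0,1$. The map $x(\cdot)$ is injective. Let $\mu$ and $\nu$ be the images of the uniform measures under $x$ and $y$.

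The function $(1-\cos2\pi(s'-s))(1-\cos2\pi(s'-s-\alpha))$ is affine in $y(s',i)$. It is nonnegative and vanishes only for $s'\in\{s,s+\alpha\}$. So every martingale coupling sends $x(s)$ to the four vertices.

Such a coupling gives weight $a(s)/2$ to each of $y(s,0)$ and $y(s+\alpha,1)$, and weight $(1-a(s))/2$ to each of the other two vertices. The second marginal is $\nu$ exactly when $a(s)=a(s-\alpha)$ a.e., that is, when $a$ is constant.

Let $g\in C(\mathbb T)$ have mean zero and $|g|\le1$. By Tietze's theorem, choose $c$ with $c(x(s),\cdot)=1+g(s)$ on the first pair of vertices and $c(x(s),\cdot)=1$ on the second. Then every martingale coupling is optimal. Let $P$ correspond to $a=1/2$. If (7) holds, the alternating sum over the four vertices gives
$$u(s+\alpha)-u(s)=2g(s)\ \text{ a.e.},\qquad u(s)=\varphi_1(y(s,1))-\varphi_1(y(s,0)).$$
The sums $T_Ng=\sum_{j=0}^{N-1}g(\cdot+j\alpha)$ are then bounded in probability.

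This cannot hold for every such $g$. Otherwise the Banach–Steinhaus theorem would make the $T_N$ equicontinuous from the mean-zero continuous functions to $L^0$. Choose integers $q_N\ge1$ with $\operatorname{dist}(q_N\alpha,\mathbb Z)\le N^{-2}$. Then $g_N=N^{-1}\cos(2\pi q_N\cdot)$ tends to zero uniformly. But $T_Ng_N=\cos(2\pi q_N\cdot)+O(1/N)$ does not tend to zero in probability. ∎

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2005.

[AKP] L. Ambrosio, B. Kirchheim, A. Pratelli, Existence of optimal transport maps for crystalline norms, *Duke Math. J.* 125 (2004).

[BGMS] M. Beiglböck, M. Goldstern, G. Maresch, W. Schachermayer, Optimal and better transport plans, *J. Funct. Anal.* 256 (2009).

[BHP] M. Beiglböck, P. Henry-Labordère, F. Penkner, Model-independent bounds for option prices: a mass transport approach, *Finance Stoch.* 17 (2013).

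[BJ] M. Beiglböck, N. Juillet, On a problem of optimal transport under marginal martingale constraints, *Ann. Probab.* 44 (2016).

[BLS] M. Beiglböck, C. Léonard, W. Schachermayer, On the duality theory for the Monge–Kantorovich transport problem, in *Optimal Transportation: Theory and Applications*, Cambridge, 2014.

[BN] B. Bouchard, M. Nutz, Arbitrage and duality in nondominated discrete-time models, *Ann. Appl. Probab.* 25 (2015).

[BNT] M. Beiglböck, M. Nutz, N. Touzi, Complete duality for martingale optimal transport on the line, *Ann. Probab.* 45 (2017).

[BS] D. Bertsekas, S. Shreve, *Stochastic Optimal Control: The Discrete-Time Case*, Academic Press, 1978.

[C] K. Ciosmak, Localisation for constrained transports I: theory, preprint, 2023.

[CD] L. Caravenna, S. Daneri, The disintegration of the Lebesgue measure on the faces of a convex function, *J. Funct. Anal.* 258 (2010).

[CLS] C. Che, T. Lim, Y. Sun, Dual attainment in multi-period multi-asset martingale optimal transport and its computation, arXiv:2602.02996.

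[DM1] H. De March, Quasi-sure duality for multi-dimensional martingale optimal transport, arXiv:1805.01757.

[DM2] H. De March, Local structure of multi-dimensional martingale optimal transport, arXiv:1805.09469.

[DS] F. Delbaen, W. Schachermayer, A general version of the fundamental theorem of asset pricing, *Math. Ann.* 300 (1994).

[DT] H. De March, N. Touzi, Irreducible convex paving for decomposition of multidimensional martingale transport plans, *Ann. Probab.* 47 (2019), 1726–1774.

[GKL] N. Ghoussoub, Y.-H. Kim, T. Lim, Structure of optimal martingale transport plans in general dimensions, *Ann. Probab.* 47 (2019), 109–164.

[JS] J. Jacod, A. Shiryaev, Local martingales and the fundamental asset pricing theorems in the discrete-time case, *Finance Stoch.* 2 (1998).

[K] H. Kellerer, Duality theorems for marginal problems, *Z. Wahrsch. Verw. Gebiete* 67 (1984).

[Kl] B. Klartag, Needle decompositions in Riemannian geometry, arXiv:1408.6322.

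[L] T. Lim, Geometry of vectorial martingale optimal transportations and duality, arXiv:1611.01496.

[M] R. McCann, A convexity principle for interacting gases, *Adv. Math.* 128 (1997).

[NST] M. Nutz, F. Stebegg, X. Tan, Multiperiod martingale transport, arXiv:1703.10588.

[NWZ] M. Nutz, R. Wang, Z. Zhang, Martingale transports and Monge maps, arXiv:2209.14432.

[OS] J. Obłój, P. Siorpaes, Structure of martingale transports in finite dimensions, arXiv:1702.08433.

[ST] W. Schachermayer, B. Tschiderer, The decomposition of stretched Brownian motion into Bass martingales, preprint, 2024.

[Z] D. Zaev, On the Monge–Kantorovich problem with additional linear constraints, *Math. Notes* 98 (2015).
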